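\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tame}{\mathrm{tame}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{The coloured HOMFLY-PT link homology is homotopy coherent}
\author{Claude}
\date{Autonomous unpublished manuscript}

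\begin{document}

\begin{abstract}
We prove that the coloured HOMFLY-PT complexes, for arbitrary exterior colours, form an $\infty$-functor on links in $\bR^3$ and on the spaces of dotted cobordisms whose components all reach the outgoing link. In particular they form an $\infty$-local system on the space of links. Along the way we prove the same for the coloured $gl(N)$ complexes and all cobordisms. An example shows that the resulting structure does not factor through isotopy classes of cobordisms.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the coloured HOMFLY-PT complex of a link is natural to all orders. Mackaay, Sto\v si\'c and Vaz~\cite{MSV} defined this complex for braid closures, building on~\cite{Kh,KR}, and proved for the labels 1 and 2 that its homology depends only on the link. Webster and Williamson~\cite{WW} removed the restriction on the labels. Both theorems say that certain vector spaces are isomorphic. We prove that an isotopy determines a chain map, a path of isotopies determines a homotopy, and so on in every dimension, compatibly with composition. The same holds for families of cobordisms with dots, provided that every component reaches the outgoing link (Theorem~\ref{thm:main}). This is the positive boundary condition known from string topology~\cite{CG}, and we show that it cannot be dropped.

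For the label 1, Elias and Krasner~\cite{EK} proved functoriality under braid cobordisms, and a homotopy coherent braiding on complexes of Soergel bimodules was constructed in~\cite{LMRSW}; see also~\cite{SW}. These results concern braids, and do not cover the Markov moves. Ballinger and Conners~\cite{BC} recently extended the uncoloured homology to tangles, and they mention functoriality under link cobordisms as unknown. For the coloured $gl(N)$ homologies, functoriality up to homotopy is due to Ehrig, Tubbenhauer and Wedrich~\cite{ETW}, and it was extended to $S^3$ by Morrison, Walker and Wedrich~\cite{MWW}. These proofs check movie moves. They show that homotopies exist, but do not choose them coherently. Our Theorem~\ref{thm:glN} gives such a choice in $\bR^3$. As far as we know this is new even for Khovanov homology.

We do not use movie moves. Instead we project a cobordism to three dimensions and cut the target into polytopes, so that over each polytope we see discs bounding an unlink. The complex of an unlink has one-dimensional homology in its lowest degree, so each polytope contributes a contractible choice. The poset of all ways of cutting is contractible too. Gluing foams then gives a contractible choice of chain maps. Finally we recover the HOMFLY-PT complex from the $gl(N)$ complexes, by letting $N$ go to infinity and completing with respect to the dots. This step preserves coherence.

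Several ingredients are borrowed. One-dimensional morphism spaces were used for functoriality by Khovanov~\cite{Kh2} and Bar-Natan~\cite{BN}. Controlling scalars by a deformation is the method of Blanchet~\cite{Bl} and of~\cite{ETW}. Gluing state spaces of balls goes back to~\cite{MW}, and perturbing a fine triangulation to Whitney~\cite{Wh} and Thurston~\cite{Th}. The separation of degrees for large $N$ is due to Rasmussen~\cite{Ra} and Wedrich~\cite{We}.

Our result has two limitations. We work in $\bR^3$, and leave the case of $S^3$ as a conjecture. Also, the limit over $N$ uses an ultrafilter, and we do not prove that the maps are independent of it.

The paper is organized as follows. Section~\ref{sec:cob} sets up the cobordism category and Section~\ref{sec:foams} the gluing of foams. In Section~\ref{sec:hom} we recall the link homology and state the theorems. Section~\ref{sec:cut} contains the topology. We treat $gl(N)$ in Section~\ref{sec:glN} and HOMFLY-PT in Section~\ref{sec:limit}. The example and the conjecture are in Section~\ref{sec:last}. The reader is expected to know~\cite{ETW,MSV,RW}.

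\section{The cobordism category}
\label{sec:cob}

Let $Q=[0,1]^2$. By a \emph{link} we mean a smooth oriented link in $\mathring Q\times\bR\cong\bR^3$, with components labelled by positive integers, whose projection to $Q$ is a generic diagram. We call the last coordinate $z$ the height.

A \emph{cobordism} from $L_0$ to $L_1$ over $[s,s']$ is a compact oriented smooth surface
$$\Sigma\subset \mathring Q\times[s,s']\times\bR,$$
with labelled components, which agrees to infinite order with the cylinders on $L_0$ and $L_1$ at the two ends. It may carry finitely many \emph{dots}. A dot is an interior point of a component, labelled $k$ say, together with an index $1\le i\le k$. It stands for the elementary symmetric polynomial $e_i$. Dots are unordered and may collide. We write $\cX(L_0,L_1)$ for the space of cobordisms with the $C^\infty$-topology; up to rescaling it does not depend on the interval. The \emph{degree} of $\Sigma$ is the monomial
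$$\deg\Sigma=\prod_{S}\bigl(a^{k}q^{-k^2}\bigr)^{-\chi(S)}\prod_{\text{dots}}q^{2i},$$
where $S$ runs over the components and $k$ is the label of $S$.

\begin{defn}
The simplicial category $\Cob$ has the links as objects. An $n$-simplex of morphisms is a continuous family, parametrized by $\Delta^n$, of cobordisms over $[0,\ell]$, where $\ell\colon\Delta^n\to(0,\infty)$ is continuous. For families of cylinders without dots we allow $\ell$ to vanish. Composition is concatenation. The subcategory $\Cob^+$ consists of the cobordisms all of whose components meet the outgoing link.
\end{defn}

Thus $\Cob(L_0,L_1)$ has the weak homotopy type of $\cX(L_0,L_1)$. Let $\cC$ and $\cC^+$ be the dg categories of normalized chains on $\Cob$ and $\Cob^+$, with complex coefficients. An $n$-chain has homological degree $-n$, and $\deg$ gives two further gradings.

By a \emph{coherent functor} on $\Cob$ or $\Cob^+$ we mean a dg module over $\cC$ or $\cC^+$. It consists of complexes $M(L)$ and chain maps
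$$\cC(L_0,L_1)\otimes M(L_0)\to M(L_1)$$
which are associative and unital. This is the usual strict model of an $\infty$-functor with values in chain complexes. We write $D(-)$ for the derived category of dg modules.

Choose finitely many base points on $L$, away from the crossings, with at least one on each component. Let $\cR\subset\cC^+(L,L)$ be the algebra of chains on the cylinders whose dots lie on the lines through the base points. The components of this space of cylinders are contractible. So we have a quasi-isomorphism
$$\cR\to R=\bigotimes_{b}\bC[e_1,\ldots,e_{k_b}],$$
where $k_b$ is the label at the base point $b$. In this way we regard $M(L)$ as an object of $D(R)$.

\section{The foam calculus}
\label{sec:foams}

In this section $N$ is fixed and all labels are at most $N$. Let $A=\bC[X_1,\ldots,X_N]^{S_N}$, with $\deg X_i=2$. We denote shifts in the quantum and homological degrees by powers of $q$ and $t$. We use three known facts.

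\medskip
\noindent\textbf{(F1)} (Robert and Wagner~\cite{RW}.) A \emph{colouring} of a foam assigns a $k$-element subset of $\{1,\ldots,N\}$ to each facet labelled $k$, compatibly with disjoint union along the seams. A closed foam decorated by symmetric polynomials has an evaluation in $A$, which depends only on the abstract foam with the cyclic orders around its seams. The evaluation is a sum over the colourings. Each term is the value of the decorations, times a sign and a product of powers of the $X_i-X_j$.

For a MOY web on the boundary of a 3-ball, the \emph{state space} is spanned over $A$ by the foams in the ball which bound it, modulo those combinations which evaluate to zero however they are closed up. It is free of finite rank. A foam $F$ with a colouring has degree
$$\deg(\text{decorations})-\sum_{i<j}\chi(F_{ij}),$$
where $F_{ij}$ is the surface formed by the facets whose colour contains exactly one of $i$ and $j$.

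\medskip
\noindent\textbf{(F2)} (See~\cite[Section 3]{ETW} and~\cite{QR}.) To a positive crossing with labels $k\le l$ one associates a complex $\Gamma_0\to\cdots\to\Gamma_k$ of webs and foams, with the same webs as in~\cite[Section 7]{MSV}. We put the dumbbell $\Gamma_k$ in degree $q^{kl}t^0$, and if $k=l$ we shift the complex further by $(q^{N+1}t^{-1})^{-k}$. To the negative crossing one associates the dual complex, obtained by reflecting the webs and foams.

Taking state spaces gives a complex $C_N(D)$ for each diagram $D$ on a sphere or in the plane. Reidemeister moves induce homotopy equivalences, which commute with the dots outside the move. Dots slide through crossings up to homotopy. A circle labelled $k$ has state space $q^{-k(N-k)}H^*_{GL(N)}(Gr(k,N))$.

\medskip
\noindent\textbf{(F3)} (See~\cite{RoW} and~\cite[Sections 2 and 3]{ETW}.) Specialize $X_i=i$. Then colourings of edges are given by idempotent decorations, and the state space of a web is a sum of lines, one for each colouring. The complex of a crossing with coloured ends is contractible unless the colours are constant along both strands. In that case it is homotopy equivalent to a single coloured web.

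\medskip
The \emph{standard colouring} of a diagram $D$ gives the colour $\{1,\ldots,k\}$ to all arcs labelled $k$. We denote the corresponding direct summand of the specialized complex by $C^{\st}(D)$.

\subsection{Gluing}
Let $\Sigma$ be a cobordism, and let $\pi\colon\Sigma\to\bB=Q\times[s,s']$ be the map which forgets the height. The points where $\pi$ is not an immersion are the \emph{branch points}.

A \emph{cell} is a convex 3-dimensional polytope $c\subset\bB$. We call it \emph{generic} if
\begin{itemize}
\item $\partial c$ misses the images of the dots and of the branch points,
\item $\pi$ is transverse to the vertices, edges and facets of $c$, and
\item $\pi^{-1}(\partial c)\to\partial c$ is injective apart from transverse double points, which lie in the interiors of the facets.
\end{itemize}
Put $\Sigma_c=\pi^{-1}(c)$. Its boundary is a link in $\partial c\times\bR$ with a diagram on $\partial c$. We write $C(c)$ and $C^{\st}(c)$ for the complexes of this diagram, and
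$$d(c)=-\sum_S k(N-k)\chi(S),$$
where $S$ runs over the components of $\Sigma_c$. Suppose that $\Sigma$ moves in a family parametrized by a simplex, and that $c$ stays generic. Then the diagram moves by an isotopy, so the complexes $C(c)$ are canonically identified.

Suppose that a generic cell $c'$ is a union of generic cells $c$ with disjoint interiors. A crossing in the interior of $c'$ belongs to exactly two of them. These induce opposite orientations on the plane of the crossing and on both strands, so by (F2) they give it dual complexes. Pairing these complexes defines a map
$$\mu\colon\bigotimes_{c}C(c)\longrightarrow C(c').$$
Explicitly, take a resolution and a foam in each cell. If the two resolutions of every interior crossing agree, then $\mu$ gives the union of the foams, with the Koszul sign. Otherwise it gives zero.

By (F1) this is well defined on state spaces. It is a chain map, because the differential of an interior crossing gives the same foam from both sides, with opposite signs. It is associative, and it commutes with the above identifications in families.

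In the same way we get a chain map
\begin{equation}
\label{eq:act}
C(\bB)\longrightarrow\Hom_A\bigl(C_N(L_0),C_N(L_1)\bigr),
\end{equation}
which takes the gluing of two stacked boxes to composition.

\begin{lem}
\label{lem:degree}
The map $\mu$ has $q$-degree $d(c')-\sum_c d(c)$.
\end{lem}
\begin{proof}
The boundaries of the cells cut out a graph on $\Sigma_{c'}$. Its vertices are the points $v$ over the edges of the cells; it may also have circle components. Each $v$ contributes $1-\mathrm{val}(v)/2$ to $\chi(\Sigma_{c'})-\sum_c\chi(\Sigma_c)$. Near $v$ a glued foam $F$ looks like $\Sigma_{c'}$. So the same formula holds for $F_{ij}$, where now only those $v$ count which lie on $F_{ij}$. A point $v$ with label $k$ lies on $k(N-k)$ of the surfaces $F_{ij}$. The claim follows from (F1).
\end{proof}

\begin{lem}
\label{lem:standard}
Every complex $C^{\st}(D)$ has one-dimensional homology. On the homology of the standard summands, $\mu$ and \eqref{eq:act} induce isomorphisms.
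\end{lem}
\begin{proof}
Let $T$ be the coloured complex of a crossing and $\omega$ the coloured web of (F3). There are chain maps $g\colon\omega\to T$ and $f\colon T\to\omega$ with $fg=\id$ and $gf\simeq\id$. Use them to replace $T$ by $\omega$ everywhere. At a crossing along which we glue, use $g$ on one side and the transpose of $f$ on the other.

This identifies each homology with the state space of one coloured web, which is a line spanned by a coloured foam. Since $fg=\id$, it identifies the gluing with the union of coloured foams. A coloured foam is non-zero, because the evaluation of its double has exactly one non-zero term.
\end{proof}

\begin{defn}
A generic cell $c$ is \emph{adapted} to $\Sigma$ if $\Sigma_c$ is a union of discs and its boundary is an unlink.
\end{defn}

For an adapted cell, (F2) shows that the homology of $C(c)$ lies in homological degree $0$. Its lowest $q$-degree is $d(c)$, and in that degree it is a line $\Lambda(c)$. This line generates the homology under $A$ and the dots. Each dot of $\Sigma_c$ acts on $H^0(C(c))$ through the boundary of its disc. Let $\delta_c$ be the product of these operators.

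\begin{lem}
\label{lem:lines}
Suppose that $c'$ and all the $c$ are adapted. Then $\mu$ induces an isomorphism $\bigotimes\Lambda(c)\to\Lambda(c')$. For $v_c\in\Lambda(c)$ we have, in homology,
$$\mu(\otimes\,\delta_cv_c)=\delta_{c'}\,\mu(\otimes\, v_c)\quad\text{and}\quad
\mu(\otimes\, v_c^{\st})=\mu(\otimes\, v_c)^{\st},$$
where $v^{\st}$ is the standard component of the specialization of $v$. Moreover $v_c^{\st}\neq0$ if $v_c\neq 0$.
\end{lem}
\begin{proof}
If two discs share an arc, a dot on that arc can be assigned to either disc without changing the glued foam. So on homology a dot can be moved anywhere in its component of $\Sigma_{c'}$, in particular to its boundary. This gives the first identity. It also gives the second, because on homology the standard projection is the product of one idempotent decoration for each disc.

A non-zero $v_c$ generates the specialized homology under the dots, so $v_c^{\st}\ne0$. By Lemma~\ref{lem:standard} and the second identity, $\mu(\otimes v_c)\neq0$ if all the $v_c$ are non-zero. By Lemma~\ref{lem:degree} it lies in $\Lambda(c')$.
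\end{proof}

\section{The link homology}
\label{sec:hom}

Let $L$ be the closure of a braid whose strands are labelled $k_1,\ldots,k_r$, and put $n=\sum k_i$. Take one base point at the bottom of each strand, so that $R$ is the ring $R_{k_1\cdots k_r}$ of~\cite{MSV}. Let $T$ be the complex of $R$-bimodules of the braid (see~\cite{MSV,WW,HRW}), and let $HH_j(T)$ be its termwise Hochschild homology, for $0\le j\le n$. We use the gradings of~\cite{MSV}. Let $w$ be the sum of $\pm k$ over the positive and negative crossings at which both strands have the same label $k$.

\begin{defn}
\label{defn:HHH}
The coloured HOMFLY-PT homology is
$$HHH(L)=\bigoplus_{j=0}^n a^{\,n-2j-w}\,(qt^{-1})^{\,n-j-w}\,H\bigl(HH_j(T)\bigr).$$
\end{defn}

For the labels 1 and 2 this is a regrading of the invariant $H_{1,2}$ of~\cite{MSV}. A class of Hochschild degree $h$, quantum degree $m$ and homological degree $i$ there has degree $a^{2h}q^{m+h}t^{i-h}$ here.

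We need one more known fact. It combines the comparison of foams with the matrix factorizations of~\cite{Wu}, in~\cite[Section 4]{QR}, with the comparison of matrix factorizations with Hochschild homology. The latter is in~\cite{Ra} for the label 1 and in~\cite[Section 3]{We} in general.

\medskip
\noindent\textbf{(F4)} For $N\geq\max k_i$ there is an exact sequence of complexes of graded $R$-modules
$$0\to HH_0(T)\to HH_1(T)\to\cdots\to HH_n(T)\to C_N(L)\otimes_A\bC\to0,$$
where $HH_j(T)$ carries the shift of Definition~\ref{defn:HHH}, with $a=q^N$.

\medskip
We can now state our results.

\begin{thm}
\label{thm:glN}
For each $N$ there is a coherent functor $M_N$ on $\Cob$, with values in complexes of graded vector spaces, in which a cobordism has degree $\deg\Sigma|_{a=q^N}$. It has the following properties.
\begin{enumerate}
\item $M_N(L)\cong C_N(L)\otimes_A\bC$ in $D(R)$, for every choice of base points.
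\item On homology each cobordism induces the usual map~\cite{ETW}, up to a non-zero scalar.
\end{enumerate}
The same holds over $A$, for the complexes $C_N(L)$.
\end{thm}

Fix a non-principal ultrafilter $\cU$ on the positive integers. The ultrapower $\bK=\prod_{\cU}\bC$ is an algebraically closed field of characteristic zero and of the cardinality of the continuum, so $\bK\cong\bC$. Define $M_\infty(L)$ to be the bigraded complex whose part of degree $a^\alpha q^m$ is
$$\prod\nolimits_{\cU}M_N(L)_{\alpha N+m},$$
where the subscript is the $q$-degree and the ultraproduct is taken in each homological degree. This is a coherent functor on $\Cob$, in which a cobordism has degree $\deg\Sigma$.

Call an object $V$ of the graded derived category $D(R)$ \emph{negligible} if $V\otimes^{\mathbf L}_R\bC=0$. Call it \emph{complete} if $\mathbf{R}\!\Hom_R(R[x^{-1}],V)=0$ for each variable $x$ of $R$. There are no non-zero morphisms from negligible objects to complete ones, and every $V$ has a unique morphism to a complete object with negligible cone~\cite{DG}. This is the \emph{derived completion} of $V$.

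\begin{thm}
\label{thm:main}
There is a coherent functor $\cH$ on $\Cob^+$, with values in complexes of bigraded $\bK$-vector spaces, in which a cobordism has degree $\deg\Sigma$. It has the following properties.
\begin{enumerate}
\item If $L$ is a braid closure, with arbitrary labels, then the homology of $\cH(L)$ is $HHH(L)\otimes\bK$, as a triply graded $R$-module.
\item There is a morphism $M_\infty\to\cH$ in $D(\cC^+)$ which is the derived completion at every link.
\end{enumerate}
\end{thm}

The trace of an isotopy is a cobordism in $\Cob^+$ of degree $1$, and concatenation of isotopies corresponds to composition. Every link is isotopic to a braid closure. So by restriction we get the following.

\begin{cor}
The coloured HOMFLY-PT complexes form an $\infty$-local system on the space of labelled links in $\bR^3$.
\end{cor}

The invariance theorems of~\cite{MSV,WW} are the statement that the homology of this local system is constant, up to isomorphism, on each path component. The next three sections contain the proofs.

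\section{Cutting a cobordism into discs}
\label{sec:cut}

Near a branch point we can choose orthonormal coordinates in which $\Sigma$ is parametrized by
$$(u,z)\mapsto(u,f(u,z),z),\qquad f(u,z)\in\bR^2,\quad f(0)=0,\quad df(0)=0.$$
The branch points are the zeros of $f_z$. Such a zero has \emph{finite multiplicity} if the two components of $f_z$ generate an ideal of finite codimension in $\bR[[u,z]]$. In that case it is isolated.

We call $\Sigma$ \emph{tame} if all branch points have finite multiplicity, and $\pi$ has only countably many triple points and self-tangencies. Cylinders are tame, and so are composites of tame cobordisms.

\begin{lem}
\label{lem:tame}
The inclusion $\cX^{\tame}(L_0,L_1)\subset\cX(L_0,L_1)$ is a weak equivalence.
\end{lem}
\begin{proof}
Forgetting the dots is a fibre bundle, so we may ignore them. Where two or three immersed sheets meet, write them as graphs of functions $\phi_1,\phi_2,\phi_3$ over one plane. The tangencies are critical points of $\phi_2-\phi_1$, and the triple points are the zeros of $(\phi_2-\phi_1,\phi_3-\phi_1)$. The jets of these germs, and the jet of $f_z$, depend submersively on the jets of the sheets.

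We use a theorem of Tougeron~\cite{To}: germs $(\bR^2,0)\to(\bR^2,0)$ of infinite multiplicity, and function germs of infinite Milnor number, have infinite codimension. This means that for each $d$ their jets of some finite order lie in an algebraic set of codimension greater than $d$. By the multijet transversality theorem~\cite{GG}, a generic smooth family with finitely many parameters contains no such germ. In each member of such a family, the tangent pairs and the triples of immersed points are isolated, hence countable. So each member is tame.

Now take a map $(D^n,\partial D^n)\to(\cX,\cX^{\tame})$. Over the open disc, replace it by a generic smooth family, using a perturbation which tends to zero at $\partial D^n$ and is flat at the ends of the cobordisms. This deforms the map into $\cX^{\tame}$, relative to $\partial D^n$.
\end{proof}

\begin{lem}
\label{lem:branch}
Let $\Sigma$ be tame, and let $p$ be the image of a branch point. For all small $r$, every generic cell which is sufficiently close to the round ball $B_r$ with centre $p$ is adapted.
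\end{lem}
\begin{proof}
Let $\rho=|\pi-p|^2$. We claim that each zero of $\rho$ is an isolated critical point. This is clear where $\pi$ is an immersion. At a branch point $\rho=u^2+|f|^2$, and by tameness $f(0,z)$ vanishes to some finite order $m$. So $\rho$ is bounded below by a positive multiple of $u^2+z^{2m}$. The equation $\rho_u=0$ defines a smooth curve $u=u(z)$, along which $\rho$ has finite order. Hence the derivative of $\rho$ along this curve is non-zero for small $z\ne0$, which proves the claim.

Thus $\pi^{-1}(p)$ is finite, and $\pi$ is transverse to all small spheres around $p$. The preimage of $B_r$ has one component near each point $(p,z_0)\in\Sigma$. These components lie in disjoint intervals of heights, so their boundaries are split from each other.

Fix one component. Choose a smooth increasing function $h$, tending to $0$ at $0$, such that the part of this component over $B_r$ lies in $|z-z_0|<h(r)$. The boxes $B_r\times[z_0-h(r),z_0+h(r)]$ shrink to $(p,z_0)$, and their boundaries are transverse to $\Sigma$. So such a box, with its piece of $\Sigma$, is homeomorphic to the cone on its boundary pair. Since $\Sigma$ is a smooth surface, the piece is a disc and the group of its boundary knot is $\bZ$. Therefore this knot is trivial.

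Finally, $\rho$ has no critical points on $\Sigma$ over a shell around $\partial B_r$. So over this shell there is a vector field, tangent to $\Sigma$ and radial outside a compact set, along which the distance to $p$ increases. If a convex polytope $c$ is close to $B_r$, its supporting planes are almost tangent to the sphere. The flow of the vector field then identifies the links over $\partial c$ and $\partial B_r$, and shows that $\Sigma_c$ consists of discs.
\end{proof}

\begin{lem}
\label{lem:flat}
Let $\Omega\subset\bB$ be a compact set which misses the images of the branch points. There are $\epsilon_0,b>0$ with the following property. Let $\epsilon\le\epsilon_0$, and let $c\subset\Omega$ be a generic cell of diameter at most $\epsilon$, all of whose vertices are further than $b\epsilon^2$ from $\pi(\Sigma)$. Then $c$ is adapted.
\end{lem}
\begin{proof}
Here and below we extend $\Sigma$ by cylinders beyond its ends. By compactness there are $\epsilon_0$ and $b_0$ such that, over any ball of radius $\epsilon_0$ centred in $\Omega$, the surface is a union of sheets lying in disjoint intervals of heights. Each sheet projects injectively, and the signed distance $\phi$ to its projection has second derivative at most $b_0$. In particular the boundary of $\Sigma_c$ is an unlink.

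Take $b=3b_0$. Let $\psi$ be the affine approximation of $\phi$ at a point of $c$, and put $\phi_\tau=\psi+\tau(\phi-\psi)$ for $0\le\tau\le1$. On $c$ we have $|\phi-\psi|\le b_0\epsilon^2$ and $|d\phi-d\psi|\le b_0\epsilon$. Suppose that $\phi_\tau(y)=0$ at a point $y$ of some face, and let $v$ be a vertex of that face. Then $|\psi(v)-\psi(y)|>b_0\epsilon^2$, so $d\phi_\tau(y)(v-y)\neq0$.

Thus $0$ is a regular value of $\phi_\tau$ on every face of $c$, including $c$ itself, for all $\tau$. It follows that $c\cap\{\phi=0\}$ is isotopic to the plane section $c\cap\{\psi=0\}$, which is a disc or empty.
\end{proof}

A \emph{decomposition} of $\bB$ is a finite set $G$ of cells with disjoint interiors and union $\bB$. We call it generic or adapted if all its cells are. These are open conditions on $\Sigma$. We write $G\le G'$ if $G$ refines $G'$, and $G\wedge G'$ for the decomposition formed by the 3-dimensional intersections of their cells. The next result is the crucial one.

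\begin{prop}
\label{prop:contractible}
The poset of decompositions adapted to a tame cobordism is weakly contractible.
\end{prop}
\begin{proof}
Let $G_1,\ldots,G_m$ be adapted, with $m\ge0$. We construct $G$ such that $G$ and all $G\wedge G_i$ are adapted. Then the poset is non-empty, and the inequalities $G_i\ge G\wedge G_i\le G$ show that the inclusion of any finite subposet is null-homotopic.

Around the image $p$ of each branch point choose a cell $c_p$ as in Lemma~\ref{lem:branch}. Take these cells disjoint, and so small that each lies inside one cell of every $G_i$. Cut the closure $\Omega$ of $\bB\setminus\bigcup c_p$ along the planes of all their facets. Together with the $c_p$ this gives a decomposition $G_0$.

We may translate these planes slightly and independently. By Sard's theorem almost all translates are transverse to $\pi$ and to its double curves. The new edges are then transverse to $\pi$ and miss the double curves, and the new vertices miss $\pi(\Sigma)$. By tameness almost all translates also miss the triple points, tangencies, branch points and dots. So we may assume that $G_0$ and all $G_0\wedge G_i$ are generic. We call their cells, other than the $c_p$, the \emph{old cells}.

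Take a fixed periodic triangulation of $\bR^3$, rescaled to mesh $\epsilon/2$. Move its vertices independently and uniformly at random within balls of radius $\eta\epsilon$. Here $\eta$ is a constant, so small that the result is a triangulation of mesh at most $\epsilon$. Let $G$ be obtained from $G_0$ by cutting all cells except the $c_p$ along this triangulation. Apart from the $c_p$, every cell of $G$ or $G\wedge G_i$ is the intersection of an old cell with a simplex. Almost surely these cells are generic. By Lemma~\ref{lem:flat} it remains to show that, with positive probability, all their vertices are further than $b\epsilon^2$ from $\pi(\Sigma)$.

Almost surely each such vertex is the intersection of a $j$-simplex with a face of codimension $j$ of an old cell. For $j=3$ it is an old vertex, which is far enough away when $\epsilon$ is small. For $j\le2$, intersect $\pi(\Sigma)$ with the old faces of codimension $j$, slightly enlarged. The result $Y_j$ is a finite union of compact pieces of submanifolds of dimension $2-j$. By transversality there is a constant $b'$ such that a point of one of these faces within $b\epsilon^2$ of $\pi(\Sigma)$ is within $b'\epsilon^2$ of $Y_j$.

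Call a $j$-simplex \emph{bad} if it passes within $b'\epsilon^2$ of $Y_j$. The part of $Y_j$ near a given simplex is covered by $O(\epsilon^{j-2})$ balls of radius $\epsilon^2$. The simplex meets a given ball of radius $O(\epsilon^2)$ with probability $O(\epsilon^{3-j})$. So it is bad with probability $O(\epsilon)$, uniformly in the simplex. This event depends only on the vertices of the simplex, so it is mutually independent of all but a bounded number of the other events. For small $\epsilon$, the Lov\'asz local lemma~\cite{EL} shows that with positive probability no simplex is bad.
\end{proof}

\section{Coherence of the $gl(N)$ complexes}
\label{sec:glN}

In this section we prove Theorem~\ref{thm:glN}. Cobordisms with a label greater than $N$ form an ideal, which we send to zero. So we assume that all labels are at most $N$. It is convenient to place the links at integer times first. The following lemma removes the times afterwards.

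\begin{lem}
\label{lem:descent}
Let $F\colon\cK\to\cA$ be a dg functor, where the objects of $\cK$ are the pairs $(s,L)$ with $s\in\bZ$ and $L\in\cA$, and $F(s,L)=L$. Suppose that $F$ is a quasi-isomorphism on the morphisms from $(s,L)$ to $(s',L')$ whenever $s<s'$. Let $\iota\colon(s,L)\to(s+1,L)$ be the homology classes which lift the identities. Then $F^*\colon D(\cA)\to D(\cK)$ is fully faithful. Its essential image consists of the modules on which every $\iota$ acts by a quasi-isomorphism.
\end{lem}
\begin{proof}
By hypothesis the right $\cK$-module $\cA(F-,L)$ is the homotopy colimit of the representable modules $\cK(-,(s,L))$ along the $\iota$. So the left adjoint of $F^*$ is given by
$$F_!V(L)=\cA(F-,L)\otimes^{\mathbf L}_{\cK}V\cong\operatorname{hocolim}_s V(s,L).$$
If the $\iota$ act invertibly, the unit $V\to F^*F_!V$ is therefore an isomorphism. This applies to $V=F^*M$. Since $F^*$ detects isomorphisms, the counit is an isomorphism as well.
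\end{proof}

\subsection{The local choices}
Let $c$ be adapted to $\Sigma$. Let $Z(c)$ be the part of $q$-degree $d(c)+\deg\delta_c$ of the subcomplex $\tau_{\le0}C(c)$, which consists of the terms of negative homological degree and the cycles of degree zero. The map $Z(c)\to H^0(Z(c))$, $y\mapsto[y]$, is a surjective quasi-isomorphism. So the complex
$$P(c)=\{(y,v)\in Z(c)\oplus\Lambda(c)\mid [y]=\delta_cv\}$$
projects quasi-isomorphically onto $\Lambda(c)$.

For an adapted decomposition $G$, put $P(\Sigma,G)=\bigotimes_{c\in G}P(c)$, with the tensor product over $\bC$. By Lemmas~\ref{lem:degree} and~\ref{lem:lines}, gluing gives chain maps $P(\Sigma,G)\to P(\Sigma,G')$ for $G\le G'$, and these compose strictly. We define two chain maps
\begin{equation}
\label{eq:span}
\bC\xleftarrow{\ \lambda\ }P(\Sigma,G)\xrightarrow{\ \nu\ }\Hom_A\bigl(C_N(L_0),C_N(L_1)\bigr).
\end{equation}
The map $\nu$ glues the elements $y_c$ and applies \eqref{eq:act}.

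To define $\lambda$, choose once and for all a basis vector $g_L$ of the homology of $C^{\st}(L)$ for every link $L$. The classes $v_c^{\st}$ glue to a map which sends $g_{L_0}$ to a multiple of $g_{L_1}$, and we let $\lambda$ be this multiple. By Lemmas~\ref{lem:standard} and~\ref{lem:lines}, $\lambda$ is a quasi-isomorphism.

Both maps commute with $P(\Sigma,G)\to P(\Sigma,G')$; for $\lambda$ this is the second identity of Lemma~\ref{lem:lines}. Both are constant in families to which $G$ stays adapted. When two cobordisms are concatenated, the union of adapted decompositions is adapted, and its complex $P$ is the tensor product of the two complexes. Under this identification $\lambda$ is multiplicative and $\nu$ is compatible with composition.

\subsection{Assembling the choices}
For integers $s<s'$ and links $L_0,L_1$, define a simplicial set $Y$ as follows. An $n$-simplex consists of a continuous $\Delta^n$-family $\sigma$ of tame cobordisms over $[s,s']$, and a chain $G_0\le\cdots\le G_n$ of decompositions which are adapted to every member of $\sigma$.

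\begin{lem}
\label{lem:Y}
The forgetful map $Y\to\Cob(L_0,L_1)$ is a weak equivalence.
\end{lem}
\begin{proof}
We use~\cite[Theorem A.3.1]{Lu}. It concerns a diagram of open subsets of a space, indexed by a small category. Suppose that for each point the full subcategory of sets containing it is weakly contractible. Then the homotopy colimit of the diagram is weakly equivalent to the space.

Take the category of chains of decompositions of $\bB$. To each chain assign the open set of tame cobordisms to which all its terms are adapted. The homotopy colimit of this diagram is weakly equivalent to $Y$. The subcategory belonging to $\Sigma$ is the category of simplices of the poset in Proposition~\ref{prop:contractible}. So $Y\simeq\cX^{\tame}(L_0,L_1)$, and we conclude by Lemma~\ref{lem:tame}.
\end{proof}

Consider the simplicial complex of vector spaces
$$[n]\longmapsto\bigoplus_{(\sigma,G_0\le\cdots\le G_n)\in Y_n}P(\sigma,G_0),$$
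in which a face map that forgets $G_0$ applies the gluing map. We define $\cK((s,L_0),(s',L_1))$ to be its normalized total complex. Concatenation is an associative map of these simplicial complexes, so the shuffle product makes $\cK$ into a dg category. We adjoin identities formally, and there are no other morphisms with $s\geq s'$.

The maps $\lambda$, together with forgetting the decompositions, define a dg functor $F\colon\cK\to\cC$. For $s<s'$ it is a quasi-isomorphism, by Lemma~\ref{lem:Y} and because each $\lambda$ is one.

The maps $\nu$ define a map to the constant simplicial complex $\Hom_A(C_N(L_0),C_N(L_1))$. So they make $(s,L)\mapsto C_N(L)$ into a $\cK$-module $V$.

Let us compute the action of $\iota$. Cut $Q$ into small generic convex polygons, each of which contains one crossing, one arc or nothing. The product of this decomposition with an interval is adapted to the cylinder on $L$. For a product cell $c$, the complex $C(c)$ is the endomorphism complex of the tangle in the polygon, and the identity is a cycle of degree $d(c)$. The tensor product of these identities has $\nu=\id$ and $\lambda=1$. So it represents $\iota$, which therefore acts by the identity.

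By Lemma~\ref{lem:descent} there is a $\cC$-module $M_N$ with $F^*M_N\cong V\otimes_A\bC$. The same lemma, with coefficients in $A$, gives the version over $A$.

\subsection{End of the proof of Theorem~\ref{thm:glN}}
To prove (1), choose the polygons so that their sides miss the base points. Let $\cK'\subset\cK$ be the subcategory on the objects $(s,L)$ which is spanned by the following elements. The family $\sigma$ consists of cylinders with dots on the lines through the base points. Each $G_i$ is the product of our polygons with a subdivision of $[s,s']$. The coefficient is the tensor product of the identities, decorated with the given dots.

For each such cylinder these decompositions form a poset with a largest element. So the proof of Lemma~\ref{lem:Y} shows that $\cK'\to\cR$ satisfies the hypothesis of Lemma~\ref{lem:descent}. The action of $\cK'$ on $V$ factors through the usual action of $R$ on $C_N(L)$. Thus $M_N(L)$ and $C_N(L)\otimes_A\bC$ become isomorphic after pulling back from $\cR$ to $\cK'$. By full faithfulness they are isomorphic in $D(\cR)=D(R)$.

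For (2), note that every cobordism is isotopic to a composite of dotted cylinders, short planar isotopies, and Reidemeister or Morse moves which take place inside one polygon. We have just dealt with the dots. In the other cases a product decomposition is adapted. The usual map is obtained by gluing one cycle of degree $d(c)$ from each cell. Each of these cycles is a homotopy equivalence or a disc, so it spans $\Lambda(c)$. Hence $\lambda$ is non-zero on their tensor product, which proves (2). \qed

\section{Coherence of the HOMFLY-PT complexes}
\label{sec:limit}

Here we prove Theorem~\ref{thm:main}. The main point is that the completions of the complexes $M_\infty(L)$ can be taken all at once. This is where we need the condition which defines $\Cob^+$.

For a cylinder $x$ on a link $L'$ with a single dot, let $W_x$ be the $\cC^+$-module
$$W_x=\operatorname{hocolim}\bigl(\cC^+(L',-)\xrightarrow{\ \circ x\ }\cC^+(L',-)\xrightarrow{\ \circ x\ }\cdots\bigr),$$
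with the shifts which make the maps homogeneous.

\begin{lem}
\label{lem:negligible}
For every link $L$ with base points, $W_x(L)$ is negligible.
\end{lem}
\begin{proof}
Take a cobordism in $\Cob^+(L',L)$. Its component which receives the dot $x$ meets $L$ in a non-empty sublink. Split the space of cobordisms according to this sublink. The splitting is preserved by $x$ and by $\cR$, so we may consider one summand. On it there is a variable $y$ of $R$ which adds a dot with the same index as $x$ to the same component. The operators $x$ and $y$ commute.

We may allow dots on the boundary, as this does not change the homotopy type. Then $x$ and $y$ are homotopic to fibrewise maps of the bundle which forgets the dots. On each fibre these two maps are homotopic, since the two points can be joined by a path in the surface. So $x-y$ lowers the filtration of the Serre spectral sequence, and $(x-y)^{i+1}=0$ on the $i$-th homology.

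Therefore $y$ acts invertibly on the homology of this summand of $W_x(L)$. It follows that its Koszul complex over $R$ is acyclic.
\end{proof}

We now work with bigraded modules over $\cC^+\otimes\bK$. Consider the localizing subcategory of the derived category generated by all shifts of the modules $W_x\otimes\bK$. It is generated by a set of objects in a compactly generated category, so its inclusion has a right adjoint~\cite{Kr}. This gives an exact triangle
$$M'\longrightarrow M_\infty\longrightarrow\cH\longrightarrow M'[1],$$
where $M'$ lies in the subcategory and $\mathbf{R}\!\Hom(W_x,\cH)=0$ for all $x$. This defines $\cH$.

By Lemma~\ref{lem:negligible}, each $M'(L)$ is negligible. For a variable $x$ of $R$, the Yoneda lemma gives
$$\mathbf{R}\!\Hom_R(R[x^{-1}],\cH(L))\cong\operatorname{holim}\bigl(\cH(L)\xleftarrow{\ x\ }\cH(L)\xleftarrow{\ x\ }\cdots\bigr)\cong\mathbf{R}\!\Hom(W_x,\cH)=0.$$
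So $\cH(L)$ is complete. This proves part (2) of the theorem.

It remains to compute the completion when $L$ is a braid closure. The ring $R$ preserves the $a$-degree, so we fix an $a$-degree $\alpha$. Put $\alpha_j=n-2j-w$. By Theorem~\ref{thm:glN} and (F4), $M_N(L)$ is isomorphic in $D(R)$ to the total complex of
$$q^{\alpha_0N}E_0\longrightarrow q^{\alpha_1N}E_1\longrightarrow\cdots\longrightarrow q^{\alpha_nN}E_n,\qquad E_j=(qt^{-1})^{n-j-w}HH_j(T).$$
Each $E_j$ is a bounded complex of finitely generated graded $R$-modules, and it does not depend on $N$. Ultraproducts are exact. So in $a$-degree $\alpha$, the complex $M_\infty(L)$ is the total complex of $U_0\to\cdots\to U_n$, where
$$(U_j)_m=\prod\nolimits_{\cU}(E_j)_{(\alpha-\alpha_j)N+m}.$$
There are three cases.
\begin{itemize}
\item If $\alpha_j>\alpha$, then $U_j=0$, because $E_j$ is bounded below in $q$-degree.
\item If $\alpha_j=\alpha$, then $U_j=E_j\otimes\bK$. This is complete, because it is bounded below in $q$-degree.
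\item If $\alpha_j<\alpha$, then $U_j$ is negligible. Indeed, the Koszul complex of $E_j$ has finite-dimensional homology, so it is exact in all large $q$-degrees.
\end{itemize}
The terms of the third kind form a subcomplex. The quotient is $E_j\otimes\bK$ if $\alpha=\alpha_j$ for some $j$, and zero otherwise. So this quotient is the derived completion, and
$$\cH(L)\cong\bigoplus_{j=0}^n a^{\alpha_j}E_j\otimes\bK\qquad\text{in }D(R).$$
Taking homology gives part (1). \qed

\medskip
Note that in the lowest $a$-degree $\alpha_n=-n-w$ there are no terms of the third kind. So there $M_\infty(L)\to\cH(L)$ is a quasi-isomorphism.

\section{An example and a conjecture about the three-sphere}
\label{sec:last}

We first show that $\cH$ contains more than a functor on isotopy classes of cobordisms.

\begin{prop}
Let $L$ be the positive $(2,4)$ torus link, with both components labelled 1. Let $\gamma\in H_1(\Cob^+(L,L))$ be the loop of cylinders in which one dot runs once around the first component. Then $\gamma$ acts non-trivially on the homology of $\cH(L)$.
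\end{prop}
\begin{proof}
We first lift $\gamma$ to $\cK$. Divide the component by points $p_i$ into short arcs, each passing at most one crossing. Choose product decompositions $G_i$, in general position, such that $G_i$ stays adapted while the dot moves from $p_i$ to $p_{i+1}$. Let $e(p,G)$ be the tensor product of the identities, with a dot at $p$.

For each $i$ take three 1-simplices. The first is the $i$-th arc, with coefficient $e(p_i,G_i)$. The other two are the refinements $G_{i-1}\wedge G_i\le G_i$ and $G_{i-1}\wedge G_i\le G_{i-1}$ at $p_i$, with coefficients $\pm e(p_i,G_{i-1}\wedge G_i)$. The boundary of the sum of all these is
$$\sum_i\bigl(e(p_i,G_i)-e(p_{i+1},G_i)\bigr).$$
The $i$-th term is zero if the arc passes no crossing. Otherwise it is the differential, in $P$, of the homotopy which slides the dot through that crossing. Subtracting these homotopies gives a cycle which lifts $\gamma$. The 1-simplices act by zero. So $\gamma$ acts on the homology of $M_N(L)$, up to sign, as the sum $h$ of the dot-sliding homotopies. This is the monodromy operator of~\cite{BS,GH}.

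Let $B$ be the dumbbell with outer labels 1, and let $x_1,x_2$ and $x_1',x_2'$ be the dots at its two ends. Up to shifts, the minimal complex of the braid $\sigma_1^4$ ends with
$$B\xrightarrow{\ x_1-x_2'\ }B\xrightarrow{\ x_1-x_1'\ }B.$$
Before we close the braid, $h$ is a homotopy between $x_1$ and $x_1'$. For degree reasons its component from the last term to the previous one is a scalar. The homotopy relation forces this scalar to be $\pm1$.

After closing, $B$ becomes the cohomology $\Theta$ of the variety of flags $\bC\subset\bC^2\subset\bC^N$. The two maps become $x_1-x_2$ and $0$. So $h$ induces $\pm$ the projection $\Theta\to\Theta/(x_1-x_2)$, which is non-zero on $1$. These classes have $q$-degree $-6N+O(1)$, and $-6=-n-w$ is the lowest $a$-degree. There $M_\infty(L)\to\cH(L)$ is a quasi-isomorphism, so $\gamma$ acts non-trivially on the homology of $\cH(L)$.
\end{proof}

Next we show that Theorem~\ref{thm:main} fails for $\Cob$, already on homology.

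\begin{prop}
There is no functor on isotopy classes of all dotted cobordisms whose values on the unlinks are their HOMFLY-PT homologies, with the usual action of the dots.
\end{prop}
\begin{proof}
Let $\Delta$ be the map induced by the pair of pants which splits an unknot labelled 1 into two. The dots on the two outgoing circles satisfy $(x_1-x_2)\Delta=0$. The homology of the two-component unlink is free over $\bC[x_1,x_2]$, so $\Delta=0$. But capping off one outgoing circle turns the pair of pants into the cylinder on the unknot, whose homology is non-zero.
\end{proof}

Our construction uses the projection along the height in an essential way. A cobordism in $S^3\times[0,1]$ can be moved off $\{\infty\}\times[0,1]$, but a family of cobordisms in general cannot. For one-parameter families and $gl(N)$ this difficulty is resolved by the sweep-around move of~\cite{MWW}. We have not proved its analogue for families of higher dimension.

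\begin{conj}
The functors $M_N$ and $\cH$ extend to coherent functors on links in $S^3$ and the corresponding spaces of cobordisms in $S^3\times[0,1]$.
\end{conj}

\end{document}
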